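\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}

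\begin{document}

\title{The Homology Localization Tower of a Free Group\\ Has Length $\omega^\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every subring $R$ of the rationals, Bousfield's $HR$-localization tower of a non-abelian free group is shown to stabilize at exactly the ordinal $\omega^\omega$, whatever the rank of the group. The main point is the upper bound. It comes from a second tower, of length $\omega$, along which every finitely generated subgroup stops changing after finitely many steps.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsubsection*{Background}

Localizations are often reached by iterating a completion transfinitely. Yanovski \cite{Yan} constructed the monadic tower of a right adjoint between presentable $\infty$-categories, proved that it stabilizes, and recognized the long homology localization tower of Dror and Dwyer \cite{DrDw} as an instance of the dual construction. Convergence theorems of this kind assert that a tower stops, but they do not say where. For homology localization, the question already arises for the fundamental group, where it takes a concrete form due to Bousfield \cite{Bou75,Bou77}.

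Fix a subring $R\subseteq\QQ$. A homomorphism of groups is an \emph{$HR$-homomorphism} if it is bijective on $H_1(-;R)$ and surjective on $H_2(-;R)$. A group $L$ is \emph{$HR$-local} if $\Hom(-,L)$ takes $HR$-homomorphisms to bijections. Every group $G$ has an essentially unique $HR$-homomorphism $G\to E_RG$ to a local group, and $E_RG$ is the fundamental group of the $HR$-localization of $BG$. Bousfield builds it by a transfinite tower of central extensions, each of which kills the excess second homology of the previous stage. The stages are the quotients
\[
E_RG/\gamma_\alpha E_RG
\]
by the transfinite lower central series. The first $\alpha$ with $\gamma_\alpha E_RG=1$ is the \emph{$HR$-length} of $G$.

\begin{exa}
Let $F$ be free on two generators, so that $BF=S^1\vee S^1$. The finite stages are the $R$-localized free nilpotent groups, and stage $\omega$ is their limit, the completion $\widehat F_R$. The tower does not stop there, because $H_2(\widehat F_R;R)\neq0$. This is due to Bousfield \cite{Bou77} for $R=\ZZ$ and to Ivanov and Mikhailov \cite{IM19} for $R=\QQ$. It is the reason why completion and localization differ for a wedge of circles.
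\end{exa}

\subsubsection*{Main results}

We determine where this tower stops. Below, $\gamma^\QQ_\alpha\supseteq\gamma_\alpha$ denotes the rational transfinite lower central series.

\begin{thm*}[Length, \ref{Upper} and \ref{Lower}]
Let $F$ be a non-abelian free group of any rank and let $R\subseteq\QQ$ be a subring. The $HR$-length of $F$ is $\omega^\omega$. More precisely:
\begin{enumerate}
\item $\gamma^\QQ_{\omega^\omega}E_RF=1$.
\item $\gamma_{\omega^k}E_RF\neq1$ for every $k<\omega$.
\end{enumerate}
\end{thm*}

The main content is (1). Part (2) is a short supplement showing that the bound is sharp. The proof of (1) also shows that the transfinite behaviour is absent from each individual finitely generated subgroup.

\begin{cor*}[Local Structure, \ref{Upper}]
Every finitely generated subgroup of $E_RF$ embeds in a free prounipotent group of finite rank over $\QQ$. In particular, it is residually nilpotent.
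\end{cor*}

We do not treat $R=\FF_p$, and we do not compute the ordinal at which the Dror--Dwyer tower of \emph{spaces} stabilizes.

\subsubsection*{Completion and rank}

The obstruction to convergence is that an inverse limit can have second homology even when all the transition maps vanish on $H_2$. To exclude this, we replace Bousfield's tower by a much faster one,
\[
\dots\longrightarrow G_2\longrightarrow G_1\longrightarrow G_0 .
\]
Each step is a relative prounipotent completion along a transfinitely nilpotent module. It adds at most $\omega^e$ terms to the lower central series, for a finite $e$ depending on the step.

The groups $G_n$ are close enough to free groups that a finitely generated subgroup $H\leq G_n$ has a useful \emph{rank}. It is the dimension of the span of $H$ in the universal cocycle of $G_n$ with values in a vector space over a division ring. For a finitely generated subgroup of $\varprojlim G_n$, the ranks of its images increase with $n$ and are bounded by the number of generators. Once they are constant, the subgroup and its overgroups of the same rank map injectively down the tower, and no new second homology can appear in the limit.

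\subsubsection*{Relation to other work}

The best published bounds known to me are the lower bounds $\omega+2$ for $R=\ZZ$ \cite{IM18} and $\omega+1$ for $R=\QQ$ \cite{IM19}. I know of no earlier countable upper bound.

Section \ref{Sec2} is auxiliary and rests on Kielak's theorem about Novikov rings \cite{Kie}. Its use to produce free-by-cyclic subgroups follows Kielak and Linton \cite{KL}. The statements of that section bear on Baumslag's conjectures about parafree groups, whose connection with Novikov rings is studied in \cite{FK,FLS}; here they serve only as tools. Measuring subgroups by $L^2$-cocycles goes back to Peterson and Thom \cite{PT}. Our independent subgroups are the $L^2$-independent subgroups of Antol\'in and Jaikin-Zapirain \cite{AJ}, and Proposition \ref{Indep}(1) is known for free groups by \cite{Jai}. The use of $\Tor$ against Linnell's division ring to prove finite presentation is modelled on \cite{JL}. The construction in Section \ref{Sec3} is an infinite-dimensional relative of the Magnus embedding and of Hain's relative completion \cite{Hai}. Lemma \ref{Thin} is Strebel's argument \cite{Str}.

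\subsubsection*{Conventions}

Modules are left modules over rational group algebras unless stated otherwise.
\begin{itemize}
\item The \emph{residue fields} of $R$ are $\QQ$ and the $\FF_p$ with $p$ not invertible in $R$.
\item For a $G$-set $X$ and a field $\FF$, we write $I_\FF(X)=\ker(\FF[X]\to\FF)$ and $I(X)=I_\QQ(X)$.
\item We set $\gamma_1G=\gamma^\QQ_1G=G$ and $\gamma_{\alpha+1}G=[G,\gamma_\alpha G]$. The group $\gamma^\QQ_{\alpha+1}G$ is the preimage of the torsion in $\gamma^\QQ_\alpha G/[G,\gamma^\QQ_\alpha G]$. At limit ordinals we take intersections.
\item Prounipotent groups are affine group schemes over $\QQ$, identified with their rational points. Their modules are rational representations. We write $\cO(\bA)$ for the coordinate ring and $\Lambda(\bA)$ for its dual, the completed group algebra. The prounipotent completion of a finitely generated group $K$ is $\widehat K$.
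\end{itemize}

\section{Subgroups of Free Prounipotent Groups}\label{Sec2}

In this section we study the class $\cF$ of finitely generated groups that embed in a free prounipotent group of finite rank. We first show that they are virtually free-by-cyclic in a way that controls their modules (Proposition \ref{Novikov}). From this we deduce that there are enough independent subgroups and that cocycles extend from them (Proposition \ref{Indep}).

\subsubsection*{Ranks and Fox derivatives}

Let $G$ be locally residually torsion-free nilpotent, and let $D_G\supseteq\QQ G$ be its Linnell ring. We use the following facts \cite{Lin,DLMSY} (see also \cite{Kie}).
\begin{itemize}
\item[(D1)] The ring $D_G$ is a division ring, and it is the union of the $D_K$ over the finitely generated $K\leq G$. For nilpotent $G$ it is the Ore field of $\QQ G$. If $H\leq K$ has finite index, then $D_K=D_H\otimes_{\QQ H}\QQ K$. If $H=N\rtimes\langle t\rangle$, then $D_H$ is the Ore field of the skew Laurent ring $D_N[t^{\pm1}]$, so that $D_H\subseteq D_N((t))$.
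\item[(D2)] Let $K_j$ be torsion-free nilpotent quotients of $K$ by a decreasing sequence of normal subgroups with trivial intersection. A matrix over $\QQ K$ has the same rank over $D_K$ as over $D_{K_j}$ for $j\gg0$.
\end{itemize}
By (D2), if $T$ is a finitely presented module, then finitely many given elements span subspaces of equal dimension in $D_K\otimes T$ and in $D_{K_j}\otimes T$ for $j\gg0$. An arbitrary $T$ is a filtered colimit of such modules. Hence elements that are dependent in $D_K\otimes T$ are dependent in $D_{K_j}\otimes T$ for $j\gg0$.

We apply this when $K$ lies in a finitely generated prounipotent group $\bA$. We then let $K_j$ be its image in $\bA/\gamma_j\bA$, and put $D_j=D_{K_j}$ and $\Lambda_j=\Lambda(\bA/\gamma_j\bA)$. The completed group algebra of a finitely generated prounipotent group is a domain containing the abstract group algebra. Thus $\Lambda_j$ embeds in $D_j\otimes_{\QQ K_j}\Lambda_j$.

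Let $\bK$ be free prounipotent on $x_1,\dots,x_m$. Then $\Lambda(\bK)$ is the ring of non-commutative power series in the $x_i-1$, and the formula $w-1=\sum_i\partial_i(w)(x_i-1)$ defines the Fox cocycle $\partial\colon\bK\to\Lambda(\bK)^m$. Comparing lowest terms gives two standard facts.
\begin{itemize}
\item[(F1)] If $w\in\gamma_j\bK\smallsetminus\gamma_{j+1}\bK$ and $\bR\leq\gamma_j\bK$ is closed and normal in $\bK$, then $\partial w\neq0$ in $\Lambda(\bK/\bR)^m$.
\item[(F2)] The centralizer of $a\neq1$ is $a^\QQ$. In particular, if $a$ and $b$ do not commute, then neither do $a$ and $[a,b]$.
\end{itemize}

\begin{defn}
Let $G$ be a group whose finitely generated subgroups lie in $\cF$. Put
\[
\Omega_G=D_G\otimes_{\QQ G}I(G),\qquad dg=1\otimes(g-1),
\]
so that $d(gh)=dg+g\,dh$. For a finitely generated $K\leq G$, let $r_G(K)$ be the dimension of the span of $dK$ in $\Omega_G$, and let $\delta(K)=\dim\Omega_K$. We call $K$ \emph{independent} in $G$ if $r_G(K)=\delta(K)$. Independent subgroups are always understood to be finitely generated.
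\end{defn}

\begin{lem}\label{Pairs}
Let $K\in\cF$ and $a,b\in K$. If $da$ and $db$ are linearly dependent in $\Omega_K$, then $\langle a,b\rangle$ is cyclic.
\end{lem}
\begin{proof}
Embed $K$ in a free prounipotent group $\bK$. By (F2) it suffices to show that $a$ and $b$ commute, so suppose they do not. By (F2) again, there are arbitrarily large $j$ for which $\langle a,b\rangle$ contains some $w\in\gamma_j\bK\smallsetminus\gamma_{j+1}\bK$. For large $j$ we have $a\neq1$ in $K_j$ and $db=\lambda\,da$ in $D_j\otimes I(K)$. Applying the map $dg\mapsto g-1\in D_j$ gives $b-1=\lambda(a-1)$. With $\xi=(a-1)^{-1}da$, the identity $dg=(g-1)\xi$ therefore holds for $g=a,b$, and hence for $g=w$. Thus $dw=0$ in $D_j\otimes I(K)$. The Fox cocycle with values in $D_j\otimes\Lambda_j^m$ factors through this space, which contradicts (F1).
\end{proof}

\subsubsection*{Novikov expansions}

Call a subgroup of $K$ \emph{reachable} if it ends a finite chain $K=H_0\geq\dots\geq H_n$ of finite index subgroups with $H_{i+1}\supseteq\gamma_2^\QQ H_i$. Reachable subgroups are closed under preimages, finite intersections and normal cores. A countable group is \emph{RFRS} precisely when its reachable subgroups intersect trivially.

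\begin{lem}
Every $K\in\cF$ is RFRS.
\end{lem}
\begin{proof}
First, if $Q$ is RFRS then so is $\ZZ[Q]^s\rtimes Q$. Indeed, a non-zero $z\in\ZZ[Q]^s$ survives in $\ZZ[Q/Q']^s$ for some reachable normal $Q'$. This free abelian group is a quotient of the reachable subgroup $\ZZ[Q]^s\rtimes Q'$, so one further step excludes $z$.

Now embed $K$ in a free prounipotent group $\bK$. Put $\bR_1=\bK$, and let $\bR_{j+1}$ be the kernel of the homomorphism $\bK\to\Lambda(\bK/\bR_j)^m\rtimes\bK/\bR_j$ defined by $\partial$. By (F1), $\bR_j\leq\gamma_j\bK$. So it suffices to show that the image $Q_j$ of $K$ in $\bK/\bR_j$ is RFRS. The group $Q_j$ is solvable and $\ZZ[Q_j]$ is a domain, hence an Ore domain. The set $\partial K$ generates a finitely generated torsion-free $\ZZ[Q_j]$-module, which embeds in a free one. Thus $Q_{j+1}$ embeds in some $\ZZ[Q_j]^s\rtimes Q_j$, and we conclude by induction.
\end{proof}

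The next statement is the case of a two-term complex in \cite[Theorem 5.2]{Kie}. That theorem provides a non-empty symmetric open set of characters, from which we choose a rational one.

\begin{thm}[Kielak]\label{Kielak}
Let $K\neq1$ be finitely generated and RFRS, and let $A$ be a square matrix over $\QQ K$ that is invertible over $D_K$. There is a finite index subgroup $H=N\rtimes\langle t\rangle$ such that $A$, viewed as a map of free $\QQ H$-modules, is invertible over both $\QQ N((t))$ and $\QQ N((t^{-1}))$.
\end{thm}

A module $T$ is \emph{torsion-free} if it embeds in $D_K\otimes T$. A \emph{frame} of a finitely generated module $T$ is a free submodule $P$ such that $D_K\otimes P\to D_K\otimes T$ is bijective. Frames exist, as one can select a basis of $D_K\otimes T$ from a generating set of $T$.

\begin{prop}\label{Novikov}
Let $1\neq K\in\cF$, and suppose we are given finitely many finitely generated modules $T$ with frames $P$. There is a finite index subgroup $H=N\rtimes\langle t\rangle$ with the following properties.
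\begin{enumerate}
\item Each $T/P$ is finitely generated over $\QQ N$. The image of $T$ in $D_N((t))\otimes_{\QQ H}T=D_N((t))\otimes_{\QQ H}P$ lies in $\QQ N((t))\otimes_{\QQ H}P$.
\item If $T$ is torsion-free, then $T/P$ is free over $\QQ N$.
\item The group $N$ is free.
\item A $\QQ H$-module that is finitely presented over $\QQ N$ is projective over $\QQ N$.
\end{enumerate}
\end{prop}
\begin{proof}
Add $I(K)$, with a frame $P_0$, to the list. Since $D_K\otimes T/P=0$, the sum of the modules $T/P$ is a quotient of the cokernel of a square matrix that is invertible over $D_K$. Choose $H$ by Theorem \ref{Kielak}, and let $\chi\colon H\to\ZZ$ be the projection. Then $\QQ N((t^{\pm1}))\otimes_{\QQ H}T/P=0$, which gives the second assertion of (1). Let $f$ be the column of $\QQ H$-generators of the cokernel. Truncating the two inverse matrices gives relations $f=C_+f=C_-f$, where $C_\pm$ are matrices over $\QQ H$ supported in $\pm\chi>0$. Hence finitely many of the $t^if$ generate over $\QQ N$. This proves (1).

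Let $H$ act on $W=\QQ N((t))\otimes_{\QQ H}P_0$ by $h\cdot\xi=h\xi+dh$. If $a$ and $b$ fix $\xi$, then $da=(1-a)\xi$ and $db=(1-b)\xi$. These are dependent over $D_N((t))$, hence over $D_H$, hence in $\Omega_K$. By Lemma \ref{Pairs}, all stabilizers are locally cyclic.

Let $W_i$ be the quotient of $W$ by the series of order at least $i$. It is a free $\QQ N$-module with an affine $N$-action, and $W=\varprojlim W_i$. The cocycle becomes principal in the coinduced module of all functions on a basis. So $W_i$ is an almost equality class of functions on a free $N$-set. By the almost stability theorem \cite[Theorem III.8.5]{DD}, it is the vertex set of an $N$-tree with finite, hence trivial, edge stabilizers.

Fix a finitely generated $N_0\leq N$. Let $X_i\subseteq W_i$ and $X\subseteq W$ be the sets of points with non-trivial stabilizer in $N_0$. The group $N_0$ is the free product of a free group and the stabilizers $S$ of representatives of $X_i/N_0$. By Grushko's theorem, this orbit set is finite and so is $c_i=\sum_S(2\rk S-1)$. Applying the same reasoning to the action of each $S$ on $W_{i+1}$ gives $c_{i+1}\leq c_i$, with equality only if $X_{i+1}\to X_i$ is bijective. Therefore $X\cong X_i$ for $i\gg0$. In particular $X/N_0$ is finite, and $N_0$ is a free product of infinite cyclic groups.

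So $N$ is locally free and $\QQ N$ is a semifir. Over a semifir, products of flat modules are flat and finitely generated submodules of flat modules are free \cite{Coh}. The $\QQ N$-module $\QQ N((t))/\QQ H$ is a filtered colimit of products of copies of $\QQ N$, so it is flat. If $T$ is torsion-free, then by (1) the module $T/P$ embeds in a finite sum of copies of it. This proves (2). In particular $I(K)$ is free over $\QQ N$, so its summand $I(N)$ is projective. A torsion-free group with this property is free, by Dunwoody's theorem \cite[Chapter IV]{DD}. This proves (3).

For (4), we claim that $N_0\cap gN_0g^{-1}=1$ whenever $\chi(g)$ is large. The group $N_0$ fixes the origin of some $W_{i_0}$, so $gN_0g^{-1}$ fixes a point of $W_{i_0+\chi(g)}$. For large $\chi(g)$, a non-trivial element of the intersection therefore fixes some $\xi\in X$, and then also $g^{-1}\xi\in X$. Suppose this happens for infinitely many values of $\chi(g)$. As $X/N_0$ is finite, we find $\eta\in X$ and $g,g'\in H$ with $g\eta=g'\eta$ and $\chi(g)\neq\chi(g')$. The stabilizer of $\eta$ then contains $g^{-1}g'$ and a non-trivial element of $N$. It is thus not locally cyclic, a contradiction.

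Finally, let $Y$ be as in (4). It is induced from some finitely generated $N_0\leq N$. Since $t$ acts on $Y$, it is also induced from a module $Y_1$ over $N_1=t^jN_0t^{-j}$. For large $j$, the claim and the Mackey formula show that $Y$ is free over $\QQ N_1$. Its summand $Y_1$ is therefore projective, and so is $Y=\QQ N\otimes_{\QQ N_1}Y_1$.
\end{proof}

A $G$-module $B$ is \emph{divisible} if every $s\times s$ matrix over $\QQ G$ that is invertible over $D_G$ acts surjectively on $B^s$. Divisible modules are closed under extensions and directed unions.

\begin{cor}\label{Modules}
Let $K\in\cF$ and let $T$ be a finitely generated module.
\begin{enumerate}
\item The integral cohomological dimension of $K$ is at most $2$.
\item If $T$ is torsion-free, then it is finitely presented and $\Tor_1(D_K,T)=0$.
\item If $T$ is finitely presented and $\Tor_1(D_K,T)=0$, then $\Ext^1(T,B)=0$ for every divisible $B$. If $K\ne1$, then moreover $T$ is projective over $\QQ N$ for some $H$ as in Proposition \ref{Novikov}.
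\end{enumerate}
In particular, $H^2(K;B)=\Ext^1(I(K),B)=0$ for divisible $B$.
\end{cor}
\begin{proof}
We may assume $K\neq1$. Part (1) follows from Proposition \ref{Novikov}(3) and Serre's theorem, as $K$ is torsion-free. For the rest, recall that every $\QQ H$-module $Y$ has a resolution
\begin{equation}\label{Res}
0\to\QQ H\otimes_{\QQ N}Y\to\QQ H\otimes_{\QQ N}Y\to Y\to0 .
\end{equation}

In (2), we can arrange that $T/P$ is finitely generated and free over $\QQ N$. By \eqref{Res}, $T$ is finitely presented over $\QQ H$, hence over $\QQ K$. By (D1), $\Tor_1^{\QQ K}(D_K,T)$ is an Ore localization of $\Tor_1^{\QQ N}(D_N,T)=0$.

In (3), choose a frame $P$. Then $T/P$ is finitely presented, and both $D_K\otimes T/P$ and $\Tor_1(D_K,T/P)$ vanish. Write $T/P=C/U$, where $C=\QQ K^s/\QQ K^sA$ and $A$ is invertible over $D_K$. The module $U$ is finitely generated and $D_K\otimes U=0$. Apply Proposition \ref{Novikov} to $\QQ K^s$ with the frame $\QQ K^sA$, and to $U$ with the frame $0$. Over $\QQ N$, the module $C$ is then finitely generated free and $U$ is finitely generated. By part (4) of that proposition, $T/P$ is projective over $\QQ N$, and hence so is $T$.

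By \eqref{Res}, $T$ has projective dimension at most $1$ over $\QQ H$, and hence over $\QQ K$. It follows that $\Ext^1(T,B)=Y\otimes_{\QQ K}B$ for the finitely generated right module $Y=\Ext^1(T,\QQ K)$. Taking $B=D_K$ shows that $Y\otimes D_K=0$. Thus $Y$ is a quotient of the cokernel of a square matrix that is invertible over $D_K$, and so $Y\otimes B=0$ for divisible $B$.
\end{proof}

\subsubsection*{Independent subgroups}

Let $\cS$ be a family of subsets of a group $G$, closed under subsets, finite unions and left translations. Write $\FF^\cS$ for the module of functions $G\to\FF$ with support in $\cS$. Both $\FF N$ and $\FF N((t))$ are of this form, for $G=N$ and $G=H$ respectively.

\begin{lem}\label{Separate}
Let $X$ be a $G$-set. Suppose that for all $x\neq x'$, some homomorphism $I(X)\to\QQ^\cS$ is non-zero on $x-x'$. Then, for every field $\FF$, the module $I_\FF(X)$ embeds in a product of copies of $\FF^\cS$.
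\end{lem}
\begin{proof}
The homomorphisms $I_\FF(X)\to\FF^\cS$ are the maps
\[
x-x'\longmapsto\big(g\mapsto\varphi(g^{-1}x)-\varphi(g^{-1}x')\big),
\]
where $\varphi\colon X\to\FF$ is any function for which all these supports lie in $\cS$. Given a finite $X_0\subseteq X$, choose such functions $\varphi_1,\dots,\varphi_n\colon X\to\QQ$ that jointly separate $X_0$. Every $\FF$-valued function of $(\varphi_1,\dots,\varphi_n)$ again satisfies the support condition, and it can take arbitrary values on $X_0$. So every non-zero element supported on $X_0$ is detected.
\end{proof}

\begin{prop}\label{Indep}
Let $G$ be a countable group whose finitely generated subgroups lie in $\cF$.
\begin{enumerate}
\item Every finitely generated $S\leq G$ lies in a finitely generated $K\leq G$ with $\delta(K)=r_G(S)$. Any such $K$ is independent.
\item If $K$ is independent and $B$ is a divisible $G$-module, then every cocycle $K\to B$ extends to $G$.
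\item If $K$ is independent, then $H_2(K;B)\to H_2(G;B)$ is injective for every field $\FF$ and every $\FF G$-module $B$.
\end{enumerate}
\end{prop}
\begin{proof}
We use, for $K\leq K'$, the exact sequence
\begin{equation}\label{Rel}
0\to\QQ K'\otimes_{\QQ K}I(K)\to I(K')\to I(K'/K)\to0 .
\end{equation}

For (1), choose a finitely generated $K'\geq S$ with $r_{K'}(S)=r_G(S)$. Let $U\subseteq\Omega_{K'}$ be the span of $dS$, and put $K=\{g\in K':dg\in U\}$ and $X=K'/K$. Then $D_{K'}\otimes I(X)=\Omega_{K'}/U$, and no $x-x'$ with $x\neq x'$ vanishes in this space. By Proposition \ref{Novikov}(1) and Lemma \ref{Separate}, the $\QQ H$-module $I(X)$ embeds in a product of copies of $\QQ N((t))$, and hence in a $D_H$-vector space. Thus $I(X)$ is torsion-free. By Corollary \ref{Modules}(2) and \eqref{Rel}, the module $I(K)$ is finitely generated and $D_{K'}\otimes I(K)\cong U$. So $K$ is finitely generated and $\delta(K)=r_G(S)$. The last assertion follows from $r_G(S)\leq r_G(K)\leq\delta(K)$.

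Now let $K$ be independent and let $K'\geq K$ be finitely generated. By \eqref{Rel} and Corollary \ref{Modules}(2) for $I(K')$, the module $I(K'/K)$ satisfies the hypotheses of Corollary \ref{Modules}(3). Hence cocycles with divisible coefficients extend from $K$ to $K'$. By (1), $G$ is the union of an increasing sequence of independent subgroups starting at $K$. This gives (2).

For (3), Corollary \ref{Modules}(3) also provides $H=N\rtimes\langle t\rangle\leq K'$ such that $I(K'/K)$ is projective over $\QQ N$. By Lemma \ref{Separate}, $I=I_\FF(K'/K)$ embeds in a product of copies of the semifir $\FF N$, so it is flat over $\FF N$. Therefore $H_2(H;B\otimes I)=0$. Since $\cd K'\leq2$, the transfer is injective in degree $2$, and so $H_2(K';B\otimes I)=0$. It follows that $H_2(K;B)\to H_2(K';B)$ is injective. Now pass to the colimit over $K'$.
\end{proof}

We end by comparing ranks with numbers of topological generators.

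\begin{lem}\label{Generators}
Let $K\in\cF$.
\begin{enumerate}
\item If $K$ is a dense subgroup of a free prounipotent group of rank $m$, then $m\leq\delta(K)$.
\item If $S\leq K$ is finitely generated and its closure in $\widehat K$ has $m$ topological generators, then $r_K(S)\leq m$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), we can choose the free generators $x_i$ inside $K$. Since $\partial_i(x_l)=\delta_{il}$, the $dx_i$ are independent over every $D_j$, and hence over $D_K$.

In (2), choose the topological generators $s_i$ inside $S$, and form $K_j$ using $\bA=\widehat K$. After multiplying on the right by a common denominator, a cocycle $K\to D_j$ takes values in $\QQ K_j\subseteq\Lambda_j$. The latter is a limit of finite dimensional unipotent modules, so the cocycle extends to $\widehat K$. If it vanishes on the $s_i$, it therefore vanishes on $S$. Thus the span of $dS$ in $D_j\otimes I(K)$ has dimension at most $m$. As $I(K)$ is finitely presented, (D2) completes the proof.
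\end{proof}

\section{Hypercentral Modules and Hulls}\label{Sec3}

This section carries out one step of the tower. Its input is a group with a transfinitely unipotent module, on which every finitely generated subgroup acts through a free prounipotent group. We first enlarge the module until it detects all unipotent representations of independent subgroups (Proposition \ref{Enlarge}). This may destroy freeness, which we then restore by enlarging the group (Proposition \ref{Step}).

\subsubsection*{Degrees}

For a $G$-module $B$, put $Z_0B=0$ and $Z_{\alpha+1}B/Z_\alpha B=(B/Z_\alpha B)^G$, and take unions at limit ordinals. The \emph{degree} of an element of $Z_{\alpha+1}B\smallsetminus Z_\alpha B$ is $\alpha$.

\begin{defn}
A module $B$ has \emph{level} $e<\omega$ if $B=Z_{\omega^e}B$. It has \emph{finite level} if it has level $e$ for some $e$.
\end{defn}

\begin{lem}\label{Degree}
Let $B$ and $B'$ have finite level.
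\begin{enumerate}
\item The degree of $b\otimes b'$ is at most the natural (Hessenberg) sum of the degrees of $b$ and $b'$. In particular, modules of level $e$ are closed under tensor products.
\item For finitely generated $K\leq G$, the module $B$ is a union of finite dimensional unipotent $K$-modules. That is, it is a $\widehat K$-module.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows by induction from the identity
\[
(g-1)(b\otimes b')=(g-1)b\otimes gb'+b\otimes(g-1)b',
\]
since the natural sum is strictly increasing in each variable. For (2), let $k_1,\dots,k_n$ generate $K$ and let $b\in B$. By induction on the degree, the elements $(k_i-1)b$ lie in a finite dimensional unipotent $K$-submodule $U$. Then $U+\QQ b$ is another one.
\end{proof}

\subsubsection*{Admissible pairs}

We recall some facts about a prounipotent group $\bA$ \cite{LM,Jan}. A module $B$ is injective if and only if $H^1(\bA;B)=0$, if and only if it is a sum of copies of $\cO(\bA)$. Injectivity is preserved by tensoring with any module, by restriction to a closed subgroup, and by induction from one. The group $\bA$ is free if and only if $H^2(\bA;\QQ)=0$. Finally, $H^1(\widehat K;B)=H^1(K;B)$ for every $\widehat K$-module $B$.

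\begin{defn}
An \emph{admissible pair} $(G,M)$ consists of a countable group $G$ and a module $M\neq0$ of finite level, subject to the following condition. Every finitely generated $K\leq G$ is a dense subgroup of a free prounipotent group $\bK$, such that $M$ extends to an injective $\bK$-module. We call $\bK$ the \emph{hull} of $K$ and denote its rank by $\rho(K)$.
\end{defn}

Since $M$ contains $\cO(\bK)$, the hull is the quotient of $\widehat K$ by the kernel of its action on $M$. In particular it is unique, and for $K\leq K'$ the hull of $K$ is its closure in the hull of $K'$. All finitely generated subgroups of $G$ lie in $\cF$, so Section \ref{Sec2} applies to $G$.

\begin{prop}\label{Enlarge}
Let $(G,M)$ be admissible. There is a divisible $G$-module $J$ of finite level, with a non-zero invariant vector $1$, such that $J$ is an injective $\widehat K$-module for every independent $K\leq G$.
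\end{prop}
\begin{proof}
We first check that $M$ is divisible. Let $A$ be a square matrix over $\QQ K$ that is invertible over $D_K$, with $K$ finitely generated. The $K$-module $M$ is a sum of copies of $\cO(\bK)=\bigcup_j\cO(\bK/\gamma_j\bK)$. For large $j$ the matrix $A$ is invertible over $D_j$, so it acts injectively on row vectors over $\Lambda_j$. By duality it acts surjectively on column vectors over $\cO(\bK/\gamma_j\bK)$, as required. By Lemma \ref{Degree}(2), $B\otimes M$ is then divisible for every $B$ of finite level.

Let $M$ have level $e$, and fix an invariant vector $0\neq1\in M$. Put $J_0=M$. Given $J_i$, form the universal extension
\[
0\to J_i\to J_i'\to H^1(G;J_i)\to0,
\]
with trivial action on the quotient, so that $H^1(G;J_i)\to H^1(G;J'_i)$ is zero. Put $J_{i+1}=J_i'\otimes M$, which contains $J'_i=J_i'\otimes1$. By induction and Lemma \ref{Degree}(1), all degrees in $J_i$ are smaller than $\omega^e\cdot(i+1)$. Hence $J=\bigcup_iJ_i$ has level $e+1$, and all the modules $J_i$ and $J$ are divisible.

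Let $K$ be independent. A cocycle $K\to J$ takes values in some $J_i$. By Proposition \ref{Indep}(2) it extends to a cocycle $G\to J_i$, which is principal in $J_{i+1}$. Thus $H^1(\widehat K;J)=0$.
\end{proof}

\subsubsection*{The inductive step}

For a vector space $V$, let $T(V)=\bigoplus_jV^{\otimes j}$ be the Hopf algebra with the shuffle product and the deconcatenation coproduct. It is the coordinate ring of a free prounipotent group $\bN(V)$, with abelianization $\varepsilon\colon\bN(V)\to V^*$. Splitting off the last letter of a word gives an exact sequence
\begin{equation}\label{Shuffle}
0\to\QQ\to T(V)\to T(V)\otimes V\to0 .
\end{equation}
If $V$ is a $G$-module, then $\bN(V)\rtimes G$ acts on $\bN(V)$ by $(\nu,g)\cdot\mu=\nu\,g(\mu)$, and hence on $T(V)$. The sequence \eqref{Shuffle} is equivariant, where the action on the last factor $V$ is through $G$.

Call a surjection $\Gamma\to G$ a \emph{central tower} if it is a transfinite composite of central extensions by $\QQ$-vector spaces, with inverse limits at limit ordinals. If it has length $\mu$ and $\gamma^\QQ_\lambda G=1$, then $\gamma^\QQ_{\lambda+\mu}\Gamma=1$.

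\begin{lem}\label{Central}
If $V$ has level $e$, then $V^*\rtimes G\to G$ and $\bN(V)\rtimes G\to G$ are central towers of length at most $\omega^{e+1}$.
\end{lem}
\begin{proof}
The group $\bN(V)$ is the limit of its nilpotent quotients. The $j$-th kernel is the dual of the quotient $U_j$ of $V^{\otimes j}$ by the shuffle products, with $U_1=V$. By Lemma \ref{Degree}(1), $U_j$ has level $e$. The quotients $(Z_\alpha U_j)^*$ of $U_j^*$, for $\alpha\leq\omega^e$, refine the $j$-th step to a central tower.
\end{proof}

From now until Theorem \ref{Convergence}, we fix an $HR$-homomorphism $F\to\Pi$, where $F$ is free with basis $X$ and $\Pi$ is countable. The relative groups $H_1(\Pi,F;\QQ)$ and $H_2(\Pi,F;\QQ)$ vanish. Obstruction theory and transfinite induction therefore give:
\begin{itemize}
\item[(L)] Given a central tower $\Gamma\to G$ and a homomorphism $\Pi\to G$, every lift $F\to\Gamma$ extends uniquely to a lift $\Pi\to\Gamma$.
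\end{itemize}
We call a group $G$ \emph{short} if $\gamma^\QQ_\lambda G=1$ for some $\lambda<\omega^\omega$.

\begin{prop}\label{Step}
Let $(G,M)$ be admissible, where $G$ is a short quotient of $\Pi$. The quotient map factors as $\Pi\twoheadrightarrow G'\twoheadrightarrow G$, where $G'$ is short and belongs to an admissible pair $(G',M')$ with the following property. If $K'\leq G'$ is finitely generated and its image lies in an independent $K\leq G$, then $K'\to K$ extends to a homomorphism from the hull of $K'$ to $\widehat K$.
\end{prop}
\begin{proof}
Take $J$ as in Proposition \ref{Enlarge}, and put $V=J/\QQ\cdot1$ and $\bN=\bN(V)$. Choose $p\in J^*$ with $p(1)=1$. Then $g\mapsto p-gp$ is a cocycle with values in $V^*\subseteq J^*$. For each $x\in X$, choose $\nu_x\in\bN$ with $\varepsilon(\nu_x)=p-xp$. By (L), the assignment $x\mapsto(\nu_x,x)$ extends to a lift $\Pi\to\bN\rtimes G$. Let $G'$ be its image, which is short by Lemma \ref{Central}. By uniqueness in (L), applied to $V^*\rtimes G$,
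\begin{equation}\label{Graph}
\varepsilon(\nu)=p-gp\qquad\text{for all }(\nu,g)\in G'.
\end{equation}
Put $M'=T(V)=\cO(\bN)$. Its filtration by word length is $G'$-stable, and the quotients are the $G$-modules $V^{\otimes j}$. So if $V$ has level $e$, then $M'$ has level $e+1$.

Consider $\theta\colon\bN\to J^*$, defined by $\theta(\mu)=p-\varepsilon(\mu)$. By \eqref{Graph}, for $(\nu,g)\in G'$ we have
\[
\theta(\nu\,g(\mu))=p-\varepsilon(\nu)-g\varepsilon(\mu)=g\,\theta(\mu).
\]
Hence $\psi(j)(\mu)=\theta(\mu)(j)$ defines a $G'$-linear map $\psi\colon J\to M'$, and $\psi(1)=1$. The maps $f\mapsto f\otimes1$ and $f\otimes j\mapsto f\cdot\psi(j)$ therefore make the $G'$-module $M'$ a retract of $M'\otimes J$.

Now let $K'$ and $K$ be as in the statement. By Proposition \ref{Indep}(1), such a $K$ exists for every $K'$. Since $K$ embeds in $\widehat K$, the group $K'$ embeds in the prounipotent group $\bA=\bN\rtimes\widehat K$. Let $\bL$ be its closure. The $\bA$-module
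\[
M'\otimes J=\cO(\bA/\widehat K)\otimes J
\]
is induced from the injective $\widehat K$-module $J$. It is thus injective over $\bA$, and hence over $\bL$. As $K'$ is dense in $\bL$, the retraction above is $\bL$-linear, so $M'$ is injective over $\bL$. Consequently \eqref{Shuffle} is an injective resolution of $\QQ$ over $\bL$, and $\bL$ is free. This shows that $(G',M')$ is admissible and that $\bL$ is the hull of $K'$. The required homomorphism is the projection $\bL\to\widehat K$.
\end{proof}

\begin{cor}\label{StepCor}
In the situation of Proposition \ref{Step}, let $K'\leq G'$ be finitely generated, with image $S\leq G$.
\begin{enumerate}
\item We have $r_G(S)\leq\rho(K')\leq\delta(K')$.
\item We have $\rho(S)\leq\rho(K')$, with equality only if $K'\to S$ is an isomorphism.
\item The map $H_2(G';\QQ)\to H_2(G;\QQ)$ is zero.
\end{enumerate}
\end{cor}
\begin{proof}
Choose an independent $K\geq S$, and let $\bL$ be the hull of $K'$. It surjects onto the closure of $S$ in $\widehat K$, so (1) follows from Lemma \ref{Generators}. It also surjects onto the hull of $S$. A surjection between free prounipotent groups of the same finite rank is an isomorphism, which g	ives (2).

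Since $J$ is divisible, $H^2(K;J)=0$ by Corollary \ref{Modules}. Every class in $H^2(K;\QQ)$ is therefore the coboundary of a class in $H^1(K;V)=H^1(\widehat K;V)$, and so comes from $H^2(\widehat K;\QQ)$. Its pullback to $K'$ factors through $H^2(\bL;\QQ)=0$. Dually, $H_2(K';\QQ)\to H_2(K;\QQ)$ is zero. As $K'$ was arbitrary, (3) follows.
\end{proof}

\section{The Tower}\label{Sec4}

We now iterate Proposition \ref{Step} and show that the limit has no second homology (Proposition \ref{Limit}). The upper bound follows (Theorem \ref{Upper}), and we finish by showing that it is attained (Theorem \ref{Lower}).

\subsubsection*{Construction}

Let $V_0$ be the vector space with basis $X$, and write $x^*\in V_0^*$ for the coordinate functionals. Send each $x\in X$ to an element of $\bN(V_0)$ above $x^*$. By (L), this extends to $\Pi$. Let $G_0$ be the image and put $M_0=T(V_0)$. The group $G_0$ is short. The module $M_0$ has level $1$ and is injective over every closed subgroup of $\bN(V_0)$. By \eqref{Shuffle}, all such subgroups are free. Thus $(G_0,M_0)$ is admissible.

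Repeated application of Proposition \ref{Step} gives admissible pairs $(G_n,M_n)$ and a tower of short quotients
\[
\Pi\longrightarrow\big(\dots\longrightarrow G_2\longrightarrow G_1\longrightarrow G_0\big).
\]
We denote its limit by $\Gamma$. It satisfies $\gamma^\QQ_{\omega^\omega}\Gamma=1$.

The map $\Pi\to H_1(\Pi;R)=H_1(F;R)$ factors through $G_0$, because its target embeds in $V_0^*$. It follows that $H_1(G_n;R)=H_1(F;R)$ for all $n$, and that $H_1(F;R)\to H_1(\Gamma;R)$ is split injective.

\begin{lem}\label{Zero}
For every residue field $\FF$ of $R$, the map $H_2(G_{n+1};\FF)\to H_2(G_n;\FF)$ is zero.
\end{lem}
\begin{proof}
By Corollary \ref{Modules}(1), the group $H_2(G_n;R)$ is torsion-free. So the map on $H_2(-;R)$ vanishes by Corollary \ref{StepCor}(3). Since $H_1(G_n;R)$ is free, we have $H_2(G_n;\FF)=H_2(G_n;R)\otimes\FF$ for all $n$.
\end{proof}

\subsubsection*{Thin groups}

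\begin{defn}
A group $L$ is \emph{thin} if $\cd L\leq2$ and $H_2(L;\FF)=0$ for every residue field $\FF$ of $R$.
\end{defn}

\begin{lem}\label{Thin}
\leavevmode
\begin{enumerate}
\item The intersection of a decreasing chain of thin groups is thin.
\item A normal subgroup of a thin group, with torsion-free abelian quotient, is thin.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L$ be thin, and take a free resolution $0\to P_2\to P_1\to P_0$ of $\FF$ over $\FF L$. For $L'\leq L$, the group $H_2(L';\FF)$ is the kernel of $(P_2)_{L'}\to(P_1)_{L'}$. In (1), a non-zero cycle for the intersection involves finitely many cosets. These remain distinct for some member of the chain, which would then have a non-zero cycle. In (2), we have a map of free modules over the commutative domain $\FF[L/L']$ which is injective modulo the augmentation ideal. Considering minors shows that it is injective.
\end{proof}

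\subsubsection*{Convergence}

\begin{prop}\label{Limit}
Every finitely generated subgroup $S\leq\Gamma$ belongs to $\cF$ and is contained in a thin subgroup of $\Gamma$.
\end{prop}
\begin{proof}
Let $S_n$ be the image of $S$ in $G_n$, and put $r_n=r_{G_n}(S_n)$. By Corollary \ref{StepCor}(1), every finitely generated $K$ with $S_{n+1}\leq K\leq G_{n+1}$ satisfies
\begin{equation}\label{Ineq}
r_n\leq\rho(K)\leq\delta(K).
\end{equation}
By Proposition \ref{Indep}(1) we can choose $K$ with $\delta(K)=r_{n+1}$. Thus the sequence $r_n$ is non-decreasing. It is bounded by the number of generators of $S$, so there are $r$ and $n_0\geq1$ such that $r_n=r$ for all $n\geq n_0-1$.

For $n\geq n_0$, call a finitely generated $K$ with $S_n\leq K\leq G_n$ \emph{tight} if $\delta(K)=r$. Tight subgroups exist and are independent. Each has the same span in $\Omega_{G_n}$ as $S_n$. By Proposition \ref{Indep}(1), any two therefore lie in a third. Let $C_n\leq G_n$ be their directed union.

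Let $n>n_0$, and let $K\leq G_n$ be tight, with image $\bar K\leq G_{n-1}$. By \eqref{Ineq} and Corollary \ref{StepCor}(2),
\[
r\leq\rho(\bar K)\leq\rho(K)\leq r .
\]
Hence $K\cong\bar K$, and $\bar K$ is tight as well. For a residue field $\FF$, the map $H_2(K;\FF)\to H_2(G_{n-1};\FF)$ is then injective by Proposition \ref{Indep}(3), and it is zero by Lemma \ref{Zero}. We conclude that for $n>n_0$,
\[
C_n\to C_{n-1}\ \text{is injective}\qquad\text{and}\qquad H_2(C_n;\FF)=0 .
\]

Regard the $C_n$ as a decreasing chain of subgroups of $G_{n_0}$. Its intersection is identified with the subgroup $\varprojlim C_n\leq\Gamma$, which contains $S$. Fix a tight $K\leq G_{n_0}$. By the Mackey formula, $H_2(K\cap C_n;\FF)$ is a summand of $H_2(K;\FF[G_{n_0}/C_n])$. By Proposition \ref{Indep}(3), the latter injects into
\[
H_2(G_{n_0};\FF[G_{n_0}/C_n])=H_2(C_n;\FF)=0\qquad(n>n_0).
\]
Since $\cd K\leq2$, these groups $K\cap C_n$ are thin. By Lemma \ref{Thin}(1), so is their intersection $L$. We have $S\leq L\leq\Gamma$, and $S$ embeds in $K\in\cF$.
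\end{proof}

\begin{thm}\label{Convergence}
There is a homomorphism $\Pi\to\Gamma_\infty$ to a group with the following properties.
\begin{enumerate}
\item The composite $F\to\Gamma_\infty$ is an $HR$-homomorphism.
\item $\gamma^\QQ_{\omega^\omega}\Gamma_\infty=1$.
\item Every finitely generated subgroup of $\Gamma_\infty$ belongs to $\cF$ and lies in a thin subgroup.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\Gamma_0=\Gamma$, let $\Gamma_{\beta+1}$ be the kernel of
\[
\Gamma_\beta\longrightarrow H_1(\Gamma_\beta;R)/H_1(F;R),
\]
and take intersections at limit ordinals. Since $H_1(F;R)=H_1(\Pi;R)$, every $\Gamma_\beta$ contains the image of $\Pi$. The map $H_1(F;R)\to H_1(\Gamma_\beta;R)$ is split injective, because this holds for $\beta=0$.

We claim that $L\cap\Gamma_\beta$ is thin for every thin $L\leq\Gamma$. Limit stages are covered by Lemma \ref{Thin}(1). Assume the claim for $\beta$. By Proposition \ref{Limit}, $H_2(\Gamma_\beta;\FF)=0$ for all residue fields. By universal coefficients, $H_1(\Gamma_\beta;R)$ is torsion-free, and so is its quotient by the summand $H_1(F;R)$. Lemma \ref{Thin}(2) now gives the claim for $\beta+1$.

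Let $\Gamma_\infty$ be the value at which the chain stabilizes. Then $H_1(F;R)\cong H_1(\Gamma_\infty;R)$, and (2) and (3) hold. For a thin group, $H_2(-;R)$ is torsion-free and rationally trivial, hence zero. Thus $H_2(\Gamma_\infty;R)=0$, which gives (1).
\end{proof}

The group $\Gamma_\infty$ is not claimed to be local. It is enough that it maps to the localization.

\begin{thm}\label{Upper}
Let $F$ be any free group and let $R\subseteq\QQ$. Then
\[
\gamma^\QQ_{\omega^\omega}E_RF=1 .
\]
Moreover, every finitely generated $S\leq E_RF$ belongs to $\cF$, and its inclusion into $E_RF$ factors through a thin group.
\end{thm}
\begin{proof}
Write $\pi=E_RF$. Every finite subset of $\pi$ lies in a countable subgroup $\Pi$ with two properties:
\begin{itemize}
\item For a subgroup $F'\leq F$ generated by part of the basis, the map $F'\to\pi$ factors through an $HR$-homomorphism $F'\to\Pi$.
\item For all $\alpha\leq\omega^\omega$, we have $\Pi\cap\gamma^\QQ_\alpha\pi=\gamma^\QQ_\alpha\Pi$.
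\end{itemize}
To construct it, repeat the following countably many times. For each element obtained so far, adjoin finitely many basis elements and finitely many other elements that exhibit its class in $H_1(-;R)$ in terms of the basis. For each $2$-cycle, adjoin the elements of a bounding chain. For each $\alpha<\omega^\omega$ and each element lying in $\gamma^\QQ_{\alpha+1}\pi$, adjoin finitely many elements of $\pi$ and of $\gamma^\QQ_\alpha\pi$ that witness this. The first property then holds, and the second follows by induction on $\alpha$.

Apply Theorem \ref{Convergence} to $F'\to\Pi$. Since $\pi$ is local, the map $F'\to\pi$ extends to $\Gamma_\infty$. The composite $\Pi\to\Gamma_\infty\to\pi$ agrees with the inclusion on $F'$, so by locality it is the inclusion. Hence $\Pi$ embeds in $\Gamma_\infty$, and all assertions follow from Theorem \ref{Convergence}.
\end{proof}

\subsubsection*{Sharpness}

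Let $F_2=\langle x,y\rangle$, and write $\iota\colon\pi_\ZZ\to\pi_\QQ$ for the canonical map $E_\ZZ F_2\to E_\QQ F_2$.

\begin{lem}\label{Injective}
If $u,v\in\pi_\QQ$ do not commute, then the endomorphism of $\pi_\QQ$ with $x\mapsto u$ and $y\mapsto v$ is injective.
\end{lem}
\begin{proof}
Put $C_0=\pi_\QQ$, let $C_{\beta+1}$ be the kernel of $C_\beta\to H_1(C_\beta;\QQ)/(\QQ u+\QQ v)$, and take intersections at limit ordinals. Let $C$ be the stable value. It is $HQ$-local, since local groups are closed under limits and include the $\QQ$-vector spaces. By Lemma \ref{Thin}, the preimage of $C$ under any homomorphism from a thin group to $\pi_\QQ$ is thin. So $H_2(C;\QQ)=0$ by Theorem \ref{Upper}.

The classes of $u$ and $v$ span $H_1(C;\QQ)$. If they were dependent, we would have
\[
\gamma^\QQ_2C=\gamma^\QQ_3C=\dots=\gamma^\QQ_{\omega^\omega}C=1,
\]
although $C$ is not abelian. Thus $F_2\to C$ is an $H\QQ$-homomorphism to a local group, and it induces an isomorphism $\pi_\QQ\cong C$.
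\end{proof}

\begin{thm}\label{Lower}
For every non-abelian free group $F$, every $R\subseteq\QQ$ and every $k<\omega$, we have $\gamma_{\omega^k}E_RF\neq1$.
\end{thm}
\begin{proof}
Since $F_2$ is a retract of $F$ and $\iota$ factors through $E_RF_2$, it suffices to show that $\iota(\gamma_{\omega^k}\pi_\ZZ)\neq1$.

The groups $\pi_\ZZ$ and $\pi_\QQ$ surject onto the completions $\widehat F_\ZZ$ and $\widehat F_\QQ$ of $F_2$, the first with kernel $\gamma_\omega\pi_\ZZ$ \cite{Bou77}. Ivanov and Mikhailov \cite{IM19} prove that $H_2(\widehat F_\ZZ;\ZZ)\to H_2(\widehat F_\QQ;\QQ)$ has uncountable image. As $H_2(\pi_\QQ;\QQ)=0$, comparing the five-term exact sequences of the two surjections gives an element $u\in\gamma_\omega\pi_\ZZ$ with $\iota u\neq1$.

The group $\langle x,y,\iota u\rangle$ lies in $\cF$ by Theorem \ref{Upper}. Since $x$ and $y$ do not commute, (F2) shows that one of them, say $x$, does not commute with $\iota u$. Put $v=[u,x]\in\gamma_\omega\pi_\ZZ$. By (F2) again, $\iota u$ and $\iota v$ do not commute.

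Let $\phi$ be the endomorphism of $\pi_\ZZ$ with $x\mapsto u$ and $y\mapsto v$. By Lemma \ref{Injective}, $\iota\phi^k(x)\neq1$ for all $k$. Nilpotent groups are $H\ZZ$-local, so the image of $\phi$ lies in $\gamma_\omega\pi_\ZZ$. The three subgroups lemma gives $[\gamma_n,\gamma_\beta]\subseteq\gamma_{\beta+n}$ for finite $n$, and hence $[\gamma_\omega,\gamma_\beta]\subseteq\gamma_{\beta+\omega}$. By transfinite induction,
\[
\phi(\gamma_\alpha\pi_\ZZ)\subseteq\gamma_{\omega\cdot\alpha}\pi_\ZZ .
\]
Therefore $\phi^k(x)\in\gamma_{\omega^k}\pi_\ZZ$.
\end{proof}

\begin{rem}
The argument does not apply as it stands to $R=\FF_p$. Centralizers in a free pro-$p$ group are copies of $\ZZ_p$, so the analogue of Lemma \ref{Pairs} fails, and with it the dimension bound of Corollary \ref{Modules}.
\end{rem}

\end{document}
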